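\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\MM}{\mathfrak M}
\newcommand{\eps}{\varepsilon}
\newcommand{\htheta}{\hat\theta}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title{The computational cost of minimax estimation\\ under convex constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When the mean of a Gaussian vector in $\R^n$ lies in a known convex set, least squares is easy to compute but may exceed the minimax risk by a factor $\sqrt n$. An estimator that attains the minimax rate on every convex set exists, but it is intractable. We show that no efficient estimator can replace it.

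Suppose first that the estimator may solve $Q$ arbitrary convex programs over the set. We prove that the best possible ratio to the minimax risk is of exact order $1+\min\{\sqrt n,n/\log(2Q)\}$. Hence least squares is optimal up to $Q=e^{\sqrt n}$. Beyond that point the optimal ratio is attained by a new algorithm, which projects random perturbations onto the set.

Next, for symmetric polytopes described by linear programs, a ratio $O(\log n)$ cannot be achieved in polynomial time unless $\mathsf{NP}=\mathsf{RP}$. Under the planted clique hypothesis, a polynomial factor is lost on a fixed set of matrices defined by three standard norms.
\end{abstract}

\section{Introduction}

Consider the Gaussian sequence model
\begin{equation}
y=\theta^*+\eps,\qquad \eps\sim N(0,I_n),
\end{equation}
where $\theta^*$ belongs to a nonempty closed convex set $K\subset\R^n$. Other noise levels reduce to this one by scaling. The minimax risk is
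\[
\MM(K)=\inf_{\htheta}\sup_{\theta^*\in K}\E\|\htheta-\theta^*\|^2 ,
\]
where $\|\cdot\|$ is the Euclidean norm. We are interested in procedures that take both $y$ and $K$ as input. Such a procedure is called \emph{$\gamma(n)$-competitive} if its maximal risk over $K$ is at most $\gamma(n)\MM(K)$ for every input set $K\subset\R^n$.

The least squares estimator is the projection $\Pi_K(y)$ of $y$ onto $K$. It is $O(\sqrt n)$-competitive \cite{PN}. Chatterjee \cite{Ch} showed that it can lose such a factor, and it is suboptimal even on $\ell_p$ balls with $1<p<2$ \cite{AJPU}. Chatterjee asked for a general estimator that is minimax up to a universal constant. Neykov \cite{Ne} constructed one from nested packings of $K$, and pointed out that the answer is incomplete because the construction is intractable. This leaves the following problem.

\begin{quote}
\emph{If convex optimization over $K$ is easy, can the minimax rate over $K$ be attained efficiently, at least up to logarithmic factors?}
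\end{quote}

Positive results are known under additional structure. Linear estimators lose only a factor $O(\log N)$ on symmetric polytopes with $N$ facets \cite{JZ}. Nearly minimax polynomial-time procedures were found for certain type-2 bodies \cite{Ne25}, and in 2026 for unit balls of norms invariant under permutations and sign changes, using only an oracle for the norm \cite{Ne26}. We know of no earlier lower bound for the general problem.

We show that the answer is negative, for three ways of specifying $K$.
\begin{itemize}
\item If $K$ is accessed by solving $Q$ convex programs over it, the optimal competitive ratio is of order $1+\min\{\sqrt n,n/\log(2Q)\}$. This holds without any complexity assumption.
\item If $K$ is a symmetric polytope described by a linear program, ratio $O(\log n)$ is $\mathsf{NP}$-hard. Ratio $\exp(\sqrt{\log n})$ is impossible in polynomial time under the randomized exponential time hypothesis.
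\item On a fixed sequence of sets with small semidefinite descriptions, the planted clique hypothesis forces a ratio of at least $n^{1/12-\eta}$, where $\eta>0$ can be taken arbitrarily small.
\end{itemize}
The estimator is never required to take its values in $K$ in these lower bounds.

Our bounds on projections use the variational description of the error of convex regularized least squares in \cite{Be}, which extends that of \cite{Ch}. It expresses the error at a \emph{given} target through a localized supremum of the noise. It also applies to noise that the statistician generates, at any chosen level, and this is what drives the optimal algorithm.

Section~\ref{s:var} recalls the description and derives the bounds we need. Section~\ref{s:oracle} determines the optimal trade-off between risk and the number of convex programs. Section~\ref{s:explicit} treats explicitly described sets. Three auxiliary proofs are in the appendix.

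The closed ball of center $x$ and radius $t$ is $B(x,t)$, and $B=B(0,1)$. A set is $r$-separated if its points are at mutual distance at least $r$. The letters $c,C,C_0,C_1,\dots$ denote positive absolute constants, and $c,C$ may change between occurrences.

\section{Variational bounds on the error of a projection}\label{s:var}

Fix $\theta^*\in K$, a vector $g\in\R^n$ and a level $s>0$. Define
\[
M(t)=\sup_{x\in K\cap B(\theta^*,t)}g^T(x-\theta^*),\qquad
F(t)=sM(t)-\frac{t^2}2,\qquad H(t)=\frac{sM(t)}t ,
\]
and let $\hat r=\|\Pi_K(\theta^*+sg)-\theta^*\|$.

\begin{proposition}[\cite{Ch,Be}]\label{p:var}
The error $\hat r$ maximizes $F$ on $[0,\infty)$. The function $H$ is non-increasing on $(0,\infty)$, and $\hat r^2\le sM(\hat r)$. In particular, $H(t)\le t$ implies $\hat r\le t$.
\end{proposition}

\begin{proof}
The projection $\hat x$ maximizes $sg^T(x-\theta^*)-\|x-\theta^*\|^2/2$ over $K$, which gives the first claim. Contracting $K$ towards $\theta^*$ shows that $M(\lambda t)\ge\lambda M(t)$ for $\lambda\in[0,1]$, so $H$ is non-increasing. The inequality $(\theta^*+sg-\hat x)^T(\theta^*-\hat x)\le0$ gives $\hat r^2\le sM(\hat r)$. Thus $\hat r>t$ implies $t<\hat r\le H(\hat r)\le H(t)$.
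\end{proof}

To use this we bound $M$ in terms of the minimax risk. The following standard consequence of Fano's inequality (see \cite{Ne}) is proved in Appendix~\ref{a:entropy}.

\begin{lemma}\label{l:entropy}
Let $m\ge1$ and $\MM(K)\le m$. If $4\sqrt m\le r\le t$ and $x\in\R^n$, every $r$-separated subset $S$ of $K\cap B(x,t)$ satisfies
\[
\log|S|\le C_1m\big(1+\log(t/r)\big),\qquad C_1=1026.
\]
\end{lemma}

\begin{proposition}\label{p:proj}
Let $1\le m\le n$, $\MM(K)\le m$ and $g\sim N(0,I_n)$. Then
\begin{align}
\PP(\hat r>t)&\le C_2\,s\sqrt{nm}/t^2&&\text{for all }s>0,\ 0<t\le\sqrt n,\label{e:tail}\\
\E\hat r^2&\le C\sqrt{nm}&&\text{for }s\le\sqrt2.\label{e:lse}
\end{align}
\end{proposition}

Inequality \eqref{e:lse} is the known bound for least squares \cite{PN}.

\begin{proof}
Put $W=\E M(\sqrt n)$ and $r=4\sqrt m$. If $r\ge\sqrt n$, then $W\le n\le4\sqrt{nm}$. Otherwise Dudley's bound \cite{Ve}, truncated at scale $r$, and Lemma~\ref{l:entropy} give
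\[
W\le Cr\sqrt n+C\int_r^{\sqrt n}\sqrt{m\big(1+\log(\sqrt n/u)\big)}\,du .
\]
In both cases $W\le C_2\sqrt{nm}$. By Proposition~\ref{p:var}, $\hat r>t$ implies $sM(t)>t^2$, so \eqref{e:tail} follows from Markov's inequality.

The same proposition gives $\hat r^2\le sM(\sqrt n)(1+\hat r/\sqrt n)$, and $\hat r\le s\|g\|$ because $\Pi_K$ is $1$-Lipschitz. The Gaussian Poincar\'e inequality bounds the variance of $M(\sqrt n)$ by $n$. Hence $\E\hat r^2\le sW+s^2\sqrt{W^2+n}$.
\end{proof}

The function $F$ also indicates where \eqref{e:lse} is attained. For a unit vector $v$ and $0<\rho<R$, let
\begin{equation}\label{e:needle}
K_v=\operatorname{conv}\big(\rho B\cup\{Rv,-Rv\}\big).
\end{equation}
Take $s=1$ and the target $Rv$. Moving from $Rv$ towards $\rho g/\|g\|$ increases $M$ at a rate of about $\rho\sqrt n/R$. So $F$ keeps increasing up to radii of order $R$ as long as $R^2\ll\rho\sqrt n$: the projection is drawn to the small ball and misses the needle. This computation is only a guide. We shall prove that all procedures with a limited budget suffer in the same way, although the minimax risk of $K_v$ is small by the first part of the next lemma.

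\begin{lemma}\label{l:basic}
\begin{enumerate}
\item[(i)] If $K\subset\spn(v)+\rho B$ for a unit vector $v$, then $\MM(K)\le1+\rho^2$.
\item[(ii)] Let $\PP_a$ be the law $N(a,s^2I_n)$. For every event $E$, possibly involving independent randomization,
\[
\PP_a(E)^2\le e^{\|a-b\|^2/s^2}\,\PP_b(E).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), the estimator $vv^Ty$ has variance $1$ and bias at most $\rho$. Part (ii) is the Cauchy--Schwarz inequality, since $d\PP_a/d\PP_b$ has second moment $e^{\|a-b\|^2/s^2}$ under $\PP_b$.
\end{proof}

\section{Estimation with a budget of convex programs}\label{s:oracle}

A \emph{query} is a lower semicontinuous convex function $f:\R^n\to(-\infty,+\infty]$. The answer $\mathcal O_K(f)$ is the minimizer of $f$ over $K$ with smallest norm. If there is no minimizer with finite value, the answer is the word ``none''. Projection onto $K$, membership, linear optimization and evaluation of the gauge of $K$ each take one query. So does least squares over $K$ with any closed convex penalty.

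A \emph{$Q$-query procedure} observes $y$, makes at most $Q$ queries, and returns a vector. It may be randomized and adaptive. It has no other access to $K$, and its other computations are unrestricted. Define
\[
\Psi(n,m,Q)=m+\min\Big\{\sqrt{nm},\ \frac{nm}{\log(2Q)}\Big\}.
\]

\begin{theorem}\label{t:oracle}
Let $n\ge2$ and $Q\ge1$.
\begin{enumerate}
\item[(i)] For every $m\in[2,n]$ and every $Q$-query procedure, there are a symmetric closed convex set $K$ with $\MM(K)\le m$ and a target $\theta^*\in K$ such that
\[
\E\|\htheta-\theta^*\|^2\ge c\,\Psi(n,m,Q).
\]
\item[(ii)] There is a $Q$-query procedure such that, for every $m\in[1,n]$, every closed convex $K$ with $\MM(K)\le m$ and every $\theta^*\in K$,
\[
\E\|\htheta-\theta^*\|^2\le C\,\Psi(n,m,Q).
\]
It does not depend on $m$, queries only projections and returns a point of $K$. Its other operations are polynomial in number in $n$ and $Q$.
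\end{enumerate}
\end{theorem}

Thus least squares, which makes one query, has the optimal guarantee among procedures making up to $e^{\sqrt{nm}}$ queries. Beyond that threshold the risk is inversely proportional to $\log Q$ until it reaches the minimax rate.

\begin{corollary}\label{c:ratio}
The best competitive ratio of a $Q$-query procedure is, up to absolute constants, $1+\min\{\sqrt n,n/\log(2Q)\}$. In particular, $e^{\Theta(n)}$ queries are necessary and sufficient for a bounded ratio.
\end{corollary}

\begin{proof}
For the lower bound take $m=2$. For the upper bound, let $D$ be the diameter of $K$. A two-point argument along a segment of $K$ gives $\MM(K)\ge c\min(D^2,1)$. If $D\le1$, every $K$-valued estimator has risk at most $D^2\le\MM(K)/c$. If $D>1$, apply (ii) with $m=\max(\MM(K),1)\le C\MM(K)$.
\end{proof}

\subsection{Lower bound}

Hiding a cap from an oracle is a classical device in algorithmic convexity \cite{BF}, and bodies of the form \eqref{e:needle} appear in lower bounds for approximating the diameter \cite{BGKKLS}. Here the procedure has a hint about $v$, namely $y$, and its queries are much stronger than membership tests. The next lemma shows that a convex program still probes only one direction.

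\begin{lemma}\label{l:query}
For each query $f$ there is a unit vector $u$, depending only on $f$ and $\rho$, such that $\mathcal O_{K_v}(f)=\mathcal O_{\rho B}(f)$ whenever $R|u^Tv|<\rho$.
\end{lemma}

\begin{proof}
Let $a=\inf_{\rho B}f$. This infimum is attained if it is finite. The convex set $\{f<a\}$ is disjoint from $\rho B$, so there is a unit vector $u$ with $u^Tx\ge\rho$ on that set.

If $R|u^Tv|<\rho$, every $x\in K_v\setminus\rho B$ satisfies $u^Tx<\rho$. Hence $f\ge a$ on $K_v$. If $a=+\infty$, both answers are ``none''. Otherwise the minimizers over $\rho B$ are minimizers over $K_v$, and any further minimizer has norm larger than $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:oracle}(i)]
Set
\[
\rho^2=m-1,\qquad R^2=\frac1{16}\min\Big\{\rho\sqrt n,\ \frac{n\rho^2}{\log(2Q)}\Big\},
\]
so that $\Psi\le C(m+R^2)$. If $R<2\rho$, then $\Psi\le Cm$. A linear subspace of dimension $\lfloor m\rfloor$ has minimax risk $\lfloor m\rfloor$ and proves the claim.

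Assume $R\ge2\rho$. By Lemma~\ref{l:basic}(i), $\MM(K_v)\le m$ for all $v$. Draw $v$ uniformly from the sphere. Let $E$ be the event that the procedure, run on $y$ with the oracle of $K_v$, returns a point of $B(Rv,R/2)$.

First let $y\sim N(0,I_n)$ be independent of $v$, and write $\PP_0$ for the resulting law. Fix $y$ and the internal randomness, and run the procedure with the oracle of $\rho B$. Lemma~\ref{l:query} attaches unit vectors $u_1,\dots,u_Q$ to its queries. Let $u_{Q+1}$ be the direction of its output, chosen arbitrarily if the output is zero. None of these vectors depends on $v$.

Suppose that $|u_i^Tv|<\rho/R$ for all $i\le Q+1$. By induction on the queries, the run with $K_v$ coincides with the run with $\rho B$. Every point of $B(Rv,R/2)$ makes an angle with $v$ of cosine at least $\sqrt3/2\ge\rho/R$, so $E$ does not occur. The spherical cap bound therefore gives
\[
\PP_0(E)\le2(Q+1)e^{-a/2},\qquad a=n\rho^2/R^2 .
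\]
The choice of $R$ ensures that $a\ge16\log(2Q)$ and $R^2\le a/256$.

Now let $y=Rv+\eps$. Apply Lemma~\ref{l:basic}(ii) for each $v$, and average with Jensen's inequality:
\[
\PP(E)^2\le e^{R^2}\PP_0(E)\le4Q(2Q)^{-7}\le1/32 .
\]
Hence, for some $v$, the risk at $\theta^*=Rv\in K_v$ is at least $3R^2/16$. This is at least $c\Psi$, because $R^2\ge4\rho^2\ge2m$.
\end{proof}

\subsection{A matching algorithm}

By \eqref{e:tail}, a projection is accurate when the noise is small. Suppose that we know a point $x$ within distance $r$ of $\theta^*$, and we perturb it by Gaussian noise of level $r/\sqrt k$. By Lemma~\ref{l:basic}(ii), any likely outcome of observing $\theta^*$ at this low noise level then has probability at least of order $e^{-k}$. Repeating the experiment halves the distance to $\theta^*$, without using any data. The data are needed only to start the search and to choose among the candidates. The choice relies on the following lemma, proved in Appendix~\ref{a:select}.

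\begin{lemma}\label{l:select}
There is a rule that, given a finite nonempty set $S$ and an observation from $N(\theta^*,2I_n)$, selects $\htheta\in S$ in polynomially many operations and has the following property. If $S\subset K$, $m\ge1$ and $\MM(K)\le m$, then
\[
\E\|\htheta-\theta^*\|^2\le C\big(\dist(\theta^*,S)^2+m\big).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:oracle}(ii)]
Let $C_0$ be a large constant. If $\log(2Q)\le C_0\sqrt n$, then $\sqrt{nm}\le C\Psi$ and we return $\Pi_K(y)$; see \eqref{e:lse}. Otherwise put $k=\min\{n,\frac13\log Q\}$ and proceed as follows.
\begin{enumerate}
\item Draw $\zeta\sim N(0,I_n)$. The vectors $y'=y+\zeta$ and $y''=y-\zeta$ are independent with law $N(\theta^*,2I_n)$. Set $x_0=\Pi_K(y')$, $S_0=\{x_0\}$ and $r_j=2^{-j}\cdot4\sqrt n$.
\item For $j=0,1,\dots$, as long as $r_j\ge1$ and $|S_j|\le e^k$, do the following. For each $x\in S_j$, query
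\[
\Pi_K\big(x+r_jk^{-1/2}g\big)
\]
for $\lceil4ke^k\rceil$ fresh standard Gaussian vectors $g$. Discard the answers outside $B(x_0,2r_0)$. Using the remaining answers, extend $S_j$ greedily to a maximal $(r_{j+1}/2)$-separated set $S_{j+1}$.
\item Apply Lemma~\ref{l:select} to $y''$ and the last set $S$ constructed.
\end{enumerate}
There are at most $4\sqrt n$ rounds. The number of queries is thus at most $1+20\sqrt n\,ke^{2k}\le CQ^{2/3}\log^2Q$, which is at most $Q$ if $C_0$ is large enough.

The set $S\subset K$ is independent of $y''$, and $nm/k\le m+6nm/\log(2Q)$. So it suffices to prove
\begin{equation}\label{e:goal}
\E\dist(\theta^*,S)^2\le C\min\{\sqrt{nm},\ nm/k\}.
\end{equation}
Since $x_0\in S$, the bound $C\sqrt{nm}$ follows from \eqref{e:lse}. This proves \eqref{e:goal} when $k<C_1\sqrt{nm}$. Assume from now on that $k\ge C_1\sqrt{nm}$, and put
\[
\bar r=\max(16,32C_2)\sqrt{nm/k}\ \ge\ 16\sqrt m .
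\]

The loop does not stop while $r_j\ge\bar r$. Indeed, $S_j$ is an $(r_j/2)$-separated subset of $K\cap B(x_0,2r_0)$, so by Lemma~\ref{l:entropy}
\[
\log|S_j|\le C_1m\big(1+\log\sqrt{n/m}\big)\le C_1\sqrt{nm}\le k .
\]

With probability at least $1-e^{-n}$ we have $\|x_0-\theta^*\|\le\|y'-\theta^*\|\le r_0$. Work on this event, and suppose that $r_j\ge\bar r$ and that some $x\in S_j$ satisfies $\|x-\theta^*\|\le r_j$. Let $s=r_j/\sqrt k$ and
\[
E=\{z\in\R^n:\ \|\Pi_K(z)-\theta^*\|\le r_j/4\}.
\]
By \eqref{e:tail} with $t=r_j/4$, the complement of $E$ has probability at most $16C_2\sqrt{nm}/(r_j\sqrt k)\le1/2$ under $N(\theta^*,s^2I_n)$. By Lemma~\ref{l:basic}(ii), $E$ has probability at least $e^{-k}/4$ under $N(x,s^2I_n)$.

Consequently, except with conditional probability $e^{-k}$, one of the answers obtained from $x$ lies within $r_j/4$ of $\theta^*$. This answer is not discarded, and it lies within $r_{j+1}/2$ of $S_{j+1}$. Hence $\dist(\theta^*,S_{j+1})\le r_{j+1}$.

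By induction, $\dist(\theta^*,S)\le\bar r$ outside an event of probability at most $e^{-n}+4\sqrt n\,e^{-k}\le5\sqrt n\,e^{-\sqrt n}$. On that event use $\dist(\theta^*,S)\le\|y'-\theta^*\|$. By the Cauchy--Schwarz inequality its contribution to the expectation is at most $C$. This proves \eqref{e:goal}.
\end{proof}

\section{Application to explicit convex sets}\label{s:explicit}

An oracle bound does not exclude procedures that exploit a description of $K$. We now rule these out under standard complexity assumptions.

As in \cite{MW}, a polynomial-time estimator is a randomized algorithm that reads $y$ rounded to polynomially many bits. The reductions below are written with real numbers. Performing them with polynomially many bits changes the law of the rounded inputs by at most $2^{-n}$ in total variation, which affects none of the arguments.

\subsection{On polytopes described by linear programs}

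Here the input consists of $y$ and of rational $A,b,L$ such that
\begin{equation}\label{e:lp}
K=\{Lw:\ Aw\le b\}\subset\R^n
\end{equation}
is a nonempty centrally symmetric polytope. Linear optimization over $K$ and projection onto $K$ take polynomial time.

\begin{theorem}\label{t:np}
Suppose that a polynomial-time procedure is $\gamma(n)$-competitive on the polytopes \eqref{e:lp}, for all large $n$.
\begin{enumerate}
\item[(i)] If $\gamma(n)=O(\log n)$, then $\mathsf{NP}=\mathsf{RP}$.
\item[(ii)] If $\gamma(n)=\exp(\sqrt{\log n})$, then 3-SAT with $N$ variables can be solved in randomized time $\exp(N^{o(1)})$. In particular, the randomized exponential time hypothesis fails.
\end{enumerate}
Both conclusions hold even if the guarantee is required only when $\MM(K)\le2$.
\end{theorem}

Part (ii) excludes every polylogarithmic ratio. The set \eqref{e:lp} is a linear image of a polytope with few facets, so this does not conflict with \cite{JZ}. A worst-case hardness result for sparse regression was proved in \cite{ZWJ}. There the parameter set is not convex, and the estimator must return a sparse vector.

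The proof replaces the random needle of \eqref{e:needle} by one that encodes the solution of a formula.

\begin{proposition}\label{p:polytope}
Let $2\le d\le\ell$ be integers with $\ell$ even, and let $q\ge8\ell d$ be prime. Put $n=q^{\ell+1}$ and $\delta=\ell d/q$. Given a 3-CNF formula $\varphi$ with $d^\ell$ variables, one can construct in time $n^{O(1)}$ a description \eqref{e:lp} of a nonempty symmetric polytope $P\subset\R^n$ with the following properties.
\begin{enumerate}
\item[(a)] If $\varphi$ is unsatisfiable, then $P\subset\sqrt{11\delta}\,B$.
\item[(b)] If $\varphi$ has exactly one satisfying assignment, then $P$ contains a unit vector $v$ such that $P\subset\spn(v)+\sqrt{11\delta}\,B$.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{a:polytope}. It combines low-degree extensions \cite{BFLS} with the local distributions of Sherali and Adams \cite{SA}, a combination also found in no-signaling proofs \cite{KRR}. Hardness of approximately maximizing a quadratic function or a norm over a polytope is known \cite{BR,Br}. What we need in addition is (b): the polytope is long in only one direction, so its minimax risk is small.

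\begin{proof}[Proof of Theorem~\ref{t:np}]
By the Valiant--Vazirani theorem \cite{VV}, it is enough to give an algorithm that never accepts an unsatisfiable 3-CNF formula, and that accepts a uniquely satisfiable one with probability at least $1/2$. The reduction to this case has polynomial overhead.

Let the formula have $N$ variables, with $N$ large. Take $d=\lceil\sqrt{\log N}\rceil$, and let $\ell$ be the least even integer with $d^\ell\ge N$. Then $\ell=O(\log N/\log\log N)$, $d\le\ell$ and $\ell d\le\log^{3/2}N$. Pad the formula to $d^\ell$ variables, fixing the new ones by unit clauses.

In case (i), we may assume $\gamma(n)=a\log n$ with $a\ge1$, and we choose a prime $q\in[\log^3N,3\log^3N]$. Then $n=N^{O(1)}$ and $\gamma(n)=O(\log N)$. In case (ii), choose a prime $q\in[N,2N]$. Then $\log n=O(\log^2N/\log\log N)$ and $\gamma(n)=N^{o(1)}$. Let
\[
R=\lceil8\sqrt{\gamma(n)}\rceil,\qquad K=RP .
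\]
In both cases $11\delta R^2\le1$ for large $N$.

The algorithm repeats the following trial $\lceil4e^{R^2}\rceil$ times. It runs the estimator on $K$ and on \emph{pure noise} $y\sim N(0,I_n)$, and accepts if the output satisfies
\begin{equation}\label{e:accept}
\max_{x\in K}\htheta^Tx>\|\htheta\| .
\end{equation}
This test requires one linear program.

If the formula is unsatisfiable, then $K\subset B$ by (a), so \eqref{e:accept} never holds.

If it is uniquely satisfiable, then $\theta^*=Rv\in K$, and $\MM(K)\le2$ by (b) and Lemma~\ref{l:basic}(i). When $y\sim N(\theta^*,I_n)$, the risk is at most $2\gamma(n)\le R^2/32$. Hence $\|\htheta-\theta^*\|\le R/4$ with probability at least $1/2$. By Lemma~\ref{l:basic}(ii), the same event has probability at least $e^{-R^2}/4$ under pure noise. On this event $\htheta\ne0$ and $\htheta^T\theta^*\ge(\sqrt{15}/4)R\|\htheta\|$, so \eqref{e:accept} holds. Some trial therefore accepts with probability at least $1-1/e$.

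The running time is $e^{R^2}n^{O(1)}$. This is $N^{O(1)}$ in case (i) and $\exp(N^{o(1)})$ in case (ii).
\end{proof}

\subsection{On sparse matrices of low rank}

In Theorem~\ref{t:np} the set is part of the input. We finish with a fixed and familiar set on which the loss is polynomial, under the usual average-case assumption \cite{BeR,MW}.

\begin{assumption}[Planted clique]\label{as:pc}
Let $\eta\in(0,1/2)$. Consider testing the random graph $G(N,1/2)$ against the same graph with a clique planted on $\lfloor N^{1/2-\eta}\rfloor$ uniformly chosen vertices. For every randomized polynomial-time test, the sum of the two error probabilities has limit inferior at least $1/2$.
\end{assumption}

Identify $\R^n$, for $n=p^2$, with the $p\times p$ matrices. Set
\[
k=\lfloor(2p)^{1/2-\eta}\rfloor,\qquad \lambda=\frac1{15\sqrt{\log p}},\qquad r=\lambda k,
\]
and define
\[
K_p=\Big\{X:\ \|X\|_*\le r,\ \ \sum_i\|X_{i\cdot}\|\le r\sqrt k,\ \ \sum_j\|X_{\cdot j}\|\le r\sqrt k\Big\},
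\]
where $\|\cdot\|_*$ is the nuclear norm. Projection onto $K_p$ is a semidefinite program of polynomial size.

\begin{theorem}\label{t:pc}
For large $p$ we have $\MM(K_p)\le Ck^{5/3}$. Under Assumption~\ref{as:pc}, every polynomial-time estimator satisfies, for all large $p$,
\[
\sup_{\theta^*\in K_p}\E\|\htheta-\theta^*\|^2\ge\frac{r^2}{256}\ge\frac{ck^2}{\log p}.
\]
In particular, its maximal risk is at least $n^{1/12-\eta}\,\MM(K_p)$ for large $p$.
\end{theorem}

The estimator $\htheta=0$ has maximal risk at most $r^2$, so no efficient estimator improves on it by more than a constant factor. It is known that minimizing combinations of such norms is suboptimal for recovering sparse matrices of low rank \cite{OJFEH}, and the reduction below is that of \cite{MW,BBH}. The additional observation is that the convex set $K_p$ is itself statistically small.

\begin{proof}
\emph{Minimax risk.} Let $s=\lceil k^{4/3}\rceil\le p$. Let $K'$ be the convex hull of the matrices $ruw^T$, where $u$ and $w$ are unit vectors with at most $s$ nonzero entries; this is a ball of the norm studied in \cite{ROV}.

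For $\theta^*\in K_p$, let $\theta'$ keep only the $s$ largest rows and the $s$ largest columns of $\theta^*$. Each discarded row or column has norm at most $r\sqrt k/s$, so $\|\theta^*-\theta'\|^2\le2r^2k/s$. Also $\|\theta'\|_*\le r$, so $\theta'\in K'$ by the singular value decomposition. The estimator $\tilde\theta=\Pi_{K'}(y)$ satisfies
\[
\|\tilde\theta-\theta^*\|^2\le\|\theta'-\theta^*\|^2+2\langle\eps,\tilde\theta-\theta'\rangle .
\]
By Chevet's inequality \cite{Ve}, $\E\max_{u,w}u^T\eps w\le C\sqrt{s\log p}$. The risk is thus at most $2r^2k/s+Cr\sqrt{s\log p}\le Ck^{5/3}$.

\emph{Hardness.} Take a graph on $2p$ vertices and consider the $p^2$ pairs joining its two halves. Let $I$ and $J$ be the parts of the planted clique in the two halves, both empty under the null hypothesis. Put $\theta^*=\lambda\mathbf 1_I\mathbf 1_J^T$. Since $|I|,|J|\le k$, we have $\theta^*\in K_p$. Under the alternative, $|I|,|J|\ge k/4$ with probability tending to one, and then $\|\theta^*\|\ge r/4$.

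Let $\mu=\sqrt2\lambda$, let $\phi$ be the standard normal density, and put
\[
\omega(x)=\min\{1,\tfrac12e^{\mu x-\mu^2/2}\}.
\]
Replace each edge by a draw from the density proportional to $\omega\phi$, and each non-edge by a draw from the density proportional to $(1-\omega)\phi$. Rejection sampling does this efficiently.

The truncation in $\omega$ is active only on a set of $N(\mu,1)$-probability at most $p^{-18}$, so $\int\omega\phi=1/2-O(p^{-18})$. Therefore a sure edge is mapped to $N(\mu,1)$, and a fair coin to $N(0,1)$, each up to $O(p^{-18})$ in total variation. Given $I$ and $J$, we obtain a matrix $y_0$ whose law is $N(\sqrt2\theta^*,I_n)$ up to $o(1)$. With an independent $\zeta\sim N(0,I_n)$, the matrices $y_\pm=(y_0\pm\zeta)/\sqrt2$ are, up to the same error, independent with law $N(\theta^*,I_n)$.

Compute $\htheta$ from $y_+$, and reject the null hypothesis if $\htheta\ne0$ and $\langle\htheta,y_-\rangle\ge r\|\htheta\|/8$. Under the null this has probability $o(1)$, because $r\to\infty$.

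Suppose that the maximal risk is below $r^2/256$ for infinitely many $p$. For these $p$, under the alternative, $\|\htheta-\theta^*\|\le r/8\le\|\theta^*\|/2$ with probability at least $3/4-o(1)$. On this event $\langle\htheta,\theta^*\rangle/\|\htheta\|\ge(\sqrt3/2)\|\theta^*\|>r/5$, and the test rejects with conditional probability $1-o(1)$. The sum of the errors is at most $1/4+o(1)$, which contradicts Assumption~\ref{as:pc}.
\end{proof}

We do not know whether the ratio $\sqrt n$ of Corollary~\ref{c:ratio} is also optimal for explicitly described sets.

\appendix

\section{Proof of Lemma~\ref{l:entropy}}\label{a:entropy}

Let $r_*=4\sqrt m$, and suppose first that $t\le4r$. Contract $S$ by the factor $r_*/r$ towards one of its points. By convexity, this gives an $r_*$-separated subset of $K$ of diameter at most $8r_*$. The Kullback--Leibler divergences between the corresponding Gaussian laws are at most $512m$.

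An estimator with maximal risk at most $2m$, rounded to the nearest point of this set, errs with probability at most $8m/r_*^2=1/2$. Fano's inequality gives $\log|S|\le2(512m+\log2)\le C_1m$.

Maximal separated sets are nets. Hence, for every $r'\ge r_*$, the intersection of $K$ with a ball of radius $4r'$ is covered by $e^{C_1m}$ balls of radius $r'$. If $t\le4^jr$ with $j\ge1$, iteration covers $K\cap B(x,t)$ by $e^{(j-1)C_1m}$ balls of radius $4r$. Each contains at most $e^{C_1m}$ points of $S$. We may take $j\le1+\log(t/r)$.\qed

\section{Proof of Lemma~\ref{l:select}}\label{a:select}

For $\tau=1,2,4,\dots$, let $S^\tau$ be a maximal $\tau$-separated subset of $S$, chosen greedily. Take the smallest $\tau$ such that
\begin{equation}\label{e:check}
\log|S^\tau\cap B(x,t)|\le t^2/512\qquad\text{for all }x\in S^\tau\text{ and }t\ge2^{16}\tau .
\end{equation}
If $\tau\ge4\sqrt m$, Lemma~\ref{l:entropy} bounds the left side by $65\tau t$, so \eqref{e:check} holds. The selected value therefore satisfies $\tau\le8\sqrt m$. The rule returns the point of $S^\tau$ nearest to the observation $\theta^*+\xi$.

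Let $\bar x$ be the point of $S^\tau$ nearest to $\theta^*$, and let $D=\|\bar x-\theta^*\|\le\dist(\theta^*,S)+\tau$. A point $x$ with $\|x-\bar x\|\ge4D$ can be returned only if
\[
2\xi^T(x-\bar x)\ge\|x-\theta^*\|^2-D^2\ge\|x-\bar x\|^2/2 .
\]
This event has probability at most $\exp(-\|x-\bar x\|^2/64)$. For $t\ge\max(4D,2^{16}\tau)$, a union bound over dyadic shells and \eqref{e:check} give
\[
\PP(\|\htheta-\bar x\|\ge t)\le\sum_{i\ge0}\exp(-4^it^2/128).
\]
Integrating yields $\E\|\htheta-\theta^*\|^2\le C(D^2+\tau^2)$.\qed

\section{Proof of Proposition~\ref{p:polytope}}\label{a:polytope}

\subsection{Construction}

Let $\FF$ be the field with $q$ elements. Fix $I\subset\FF$ with $|I|=d$, and index the variables of $\varphi$ by $I^\ell$.

A function from a subset $U$ of $\FF^\ell$ to $\FF$ has \emph{low degree} if it is a polynomial of degree less than $d$ on every axis-parallel line contained in $U$. Interpolating one coordinate at a time shows that each function on $I^\ell$ has a unique low-degree extension to $\FF^\ell$.

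A \emph{piece} is a point or an axis-parallel line of $\FF^\ell$. A \emph{system of order $j$} assigns to each union $U$ of at most $j$ pieces a probability distribution $\mu_U$ on low-degree functions $u:U\to\FF$. We require that $\mu_U$ be the marginal of $\mu_{U'}$ whenever $U\subset U'$. An event involving at most $j$ pieces then has a well-defined probability $\mu(\cdot)$.

The system is \emph{valid} if each $\mu_U$ is supported on functions that are $\{0,1\}$-valued on $U\cap I^\ell$ and satisfy every clause whose variables all lie in $U$.

To a valid system $\mu$ of order $4$, attach the vector $z(\mu)\in\R^n$ with coordinates
\[
z(\mu)_{a,\beta}=q^{-\ell/2}\pi_a(\beta),\qquad \pi_a(\beta)=\mu(u(a)=\beta),\qquad a\in\FF^\ell,\ \beta\in\FF .
\]
Let $P$ be the convex hull of $0$ and all the vectors $\pm z(\mu)$.

There are at most $2q^\ell$ pieces, and a union of four pieces carries at most $q^{4d}\le n^4$ low-degree functions. A valid system is thus described by $n^{O(1)}$ nonnegative variables subject to linear equations. To describe $P$, take two copies of these variables, replace their total masses by nonnegative variables $t,t'$ with $t+t'\le1$, and subtract the two images. Since $\ell$ is even, all coefficients are rational. This gives a description \eqref{e:lp} in time $n^{O(1)}$.

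By convexity and symmetry, it suffices to prove the inclusions in (a) and (b) for the vectors $z(\mu)$.

\subsection{Two lemmas on systems}

Below, $\E_a$ and $\E_b$ denote averages over independent uniform points of $\FF^\ell$.

\begin{lemma}\label{l:spread}
For every system $\mu$ of order at least $3$ and every $e\in\FF^\ell$,
\[
\E_a\,\mu\big(u(a)=0,\ u(e)\ne0\big)\le\delta .
\]
\end{lemma}

\begin{proof}
Let $e_j$ agree with $a$ in its first $j$ coordinates and with $e$ in the others, so that $e_0=e$ and $e_\ell=a$. Using the distribution on $\{e,e_{j-1},e_j\}$,
\[
\mu\big(u(e_j)=0,u(e)\ne0\big)\le\mu\big(u(e_{j-1})=0,u(e)\ne0\big)+\mu\big(u(e_j)=0,u(e_{j-1})\ne0\big).
\]
Given $e_{j-1}$, the point $e_j$ is uniform on an axis-parallel line through $e_{j-1}$. A nonzero polynomial of degree less than $d$ on that line has fewer than $d$ zeros. So the last term has average at most $d/q$. Sum over $j=1,\dots,\ell$.
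\end{proof}

We apply this lemma to two derived systems. One is the law of $u-u'$ under the product $\mu^{\otimes2}$, defined on each $U$ as $\mu_U\otimes\mu_U$. The other is the law of $u-u^*$, where $u^*$ is a fixed low-degree function on $\FF^\ell$.

\begin{lemma}\label{l:round}
Let $\nu$ be a valid system of order $3$ with $\E_b\,\nu^{\otimes2}(u(b)\ne u'(b))\le1/8$. Then $\varphi$ has a satisfying assignment whose low-degree extension $\bar u$ satisfies $\nu(u(e)=\bar u(e))\ge3/4$ for all $e\in\FF^\ell$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:spread} applied to $u-u'$, for every $e$,
\[
\nu^{\otimes2}\big(u(e)\ne u'(e)\big)\le1/8+\delta\le1/4 .
\]
Hence some value $\bar u(e)$ of $u(e)$ has probability at least $3/4$.

Fix an axis-parallel line. Two independent draws on it agree, in expectation, on at least $3/4$ of its points. Distinct draws agree on a fraction at most $d/q\le1/8$. So the two draws coincide with probability at least $5/7$, and some polynomial has probability at least $5/7$. Since $5/7+3/4>1$, this polynomial equals $\bar u$ at every point of the line. Thus $\bar u$ has low degree.

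At any three points, $u$ agrees with $\bar u$ with probability at least $1/4$. By validity, $\bar u$ is $\{0,1\}$-valued on $I^\ell$ and satisfies every clause.
\end{proof}

\subsection{Proof of (a) and (b)}

Let $\mu$ be a valid system of order $4$. If $\pi_a(\beta)>0$, conditioning on $u(a)=\beta$ gives a valid system $\nu_{a,\beta}$ of order $3$. Call the pair $(a,\beta)$ \emph{good} if $\pi_a(\beta)>0$ and $\nu_{a,\beta}$ satisfies the hypothesis of Lemma~\ref{l:round}. By Lemma~\ref{l:spread},
\[
\E_a\sum_\beta\pi_a(\beta)^2\,\E_b\,\nu_{a,\beta}^{\otimes2}\big(u(b)\ne u'(b)\big)
=\E_a\E_b\,\mu^{\otimes2}\big(u(a)=u'(a),\,u(b)\ne u'(b)\big)\le\delta .
\]
Therefore
\begin{equation}\label{e:bad}
\E_a\sum_{\beta:\,(a,\beta)\text{ not good}}\pi_a(\beta)^2\le8\delta .
\end{equation}
If $\varphi$ is unsatisfiable, no pair is good by Lemma~\ref{l:round}. Then \eqref{e:bad} says that $\|z(\mu)\|^2\le8\delta$, which proves (a).

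Suppose that $\varphi$ has exactly one satisfying assignment, with extension $u^*$. The point masses at the restrictions of $u^*$ form a valid system. Its image is the unit vector $v\in P$ with coordinates $v_{a,\beta}=q^{-\ell/2}\mathbf 1\{\beta=u^*(a)\}$. Put $\psi(a)=\pi_a(u^*(a))$ and $\bar\psi=\E_a\psi(a)$. Then
\begin{equation}\label{e:split}
\|z(\mu)-\bar\psi v\|^2=\E_a(\psi(a)-\bar\psi)^2+\E_a\sum_{\beta\ne u^*(a)}\pi_a(\beta)^2 .
\end{equation}
Lemma~\ref{l:spread}, applied to $u-u^*$, gives
\begin{equation}\label{e:cross}
\E_a\E_b\,\mu\big(u(b)=u^*(b),\ u(a)\ne u^*(a)\big)\le\delta .
\end{equation}
Since $0\le\psi\le1$, the first term of \eqref{e:split} is at most $\E_a\E_b(\psi(b)-\psi(a))_+$, which is at most $\delta$ by \eqref{e:cross}.

For a good pair, Lemma~\ref{l:round} and uniqueness of the satisfying assignment give $\nu_{a,\beta}(u(b)=u^*(b))\ge3/4$ for every $b$. Hence
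\[
\pi_a(\beta)^2\le\pi_a(\beta)\le\tfrac43\,\E_b\,\mu\big(u(a)=\beta,\ u(b)=u^*(b)\big).
\]
By \eqref{e:cross}, the good pairs contribute at most $4\delta/3$ to the second term of \eqref{e:split}. By \eqref{e:bad}, the other pairs contribute at most $8\delta$. The total is at most $11\delta$, which proves (b).\qed

\end{document}
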